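# Resolution of singularities of vector fields in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every rank one foliation on a smooth variety in characteristic zero becomes log canonical after finitely many weighted blow-ups. The same holds on a complex manifold near any compact set. This was known in dimension at most three. The algorithm is canonical and memoryless: one blows up the worst locus of a single invariant, and the invariant improves at every step.

## 1. Introduction

A vector field is *elementary* at a point if it does not vanish there, or if its linear part is not nilpotent. A rank one foliation on a smooth variety is log canonical exactly when its local generators are elementary [MP, Fact I.ii.4]. The resolution problem asks whether blowing up can always achieve this.

**Previous results.** Seidenberg solved the problem in dimension two [Sei]. In dimension three it was solved by Panazzolo for real analytic vector fields [Pan], and by McQuillan and Panazzolo for complex and algebraic foliations [MP]; see also [CRS]. From dimension three on, ordinary blow-ups do not suffice, and one must allow weighted blow-ups and orbifolds [Pan, MP]. In arbitrary dimension, Abramovich, Belotto da Silva, Temkin and Włodarczyk resolved Darboux totally integrable foliations [ABTW]. The general problem has remained open in dimension at least four; see the 2026 survey [CS].

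For ideals, the memoryless or "dream" algorithm of [ATW, McQ] repeatedly blows up the best admissible weighted center. Temkin [Tem25] develops this theory around the canonical center itself. We construct canonical centers for vector fields.

**Theorem A.** *Let $X$ be a smooth variety, or a smooth Deligne–Mumford stack of finite type, over a field of characteristic zero. Let $\mathcal F$ be a rank one foliation on $X$. There is a finite sequence of weighted blow-ups of smooth Deligne–Mumford stacks*
$$X_r\to\dots\to X_0=X$$
*such that the induced foliation $\mathcal F_r$ is log canonical.*

*Each center is supported on a smooth closed substack of the non-log-canonical locus, and depends only on $(X_i,\mathcal F_i)$. The sequence commutes with field extensions and, up to omitting empty blow-ups, with étale morphisms. The same result holds for a complex manifold over a neighbourhood of any compact set.*

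Here is the invariant. Assume $X$ has pure dimension $n$. A *weighting* at $p$ is a monomial valuation, given by formal coordinates $x_i$ and weights $g_1\ge\dots\ge g_n\ge0$. It is *admissible* for a subsheaf $\Xi\subset T_X$ if every monomial $x^\alpha\partial_i$ occurring in an element of $\Xi_p$ satisfies
$$\langle g,\alpha\rangle-g_i\ge1 .$$
Let $w(p)$ be the lexicographically least admissible weight vector, and put $w(p)=\infty$ if there is none. Smaller values mean worse singularities. If $\Xi$ is generated by one vector field, then $w(p)=\infty$ exactly when that field is elementary at $p$.

**Theorem B.** *Let $\Xi\subset T_X$ be coherent and nonzero on every component of $X$.*

1. *If $w(p)$ is finite, it is rational and is attained by a unique admissible weighting.*
2. *Every $p$ has a neighbourhood on which $w\ge w(p)$. If the minimum $w^*$ of $w$ is finite, the locus $\{w=w^*\}$ is smooth and closed, and the optimal weightings define a weighted center along it.*
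3. *On the weighted blow-up of this center, the controlled transform of $\Xi$ has $w>w^*$ everywhere.*
4. *In fixed dimension there is no infinite strictly increasing sequence of values of $w$.*

**Corollary C.** *In the algebraic case of Theorem A, let $D\subset X$ be a reduced divisor. There is a sequence of weighted blow-ups $X'\to X$ such that the preimage of $D$ and the exceptional divisors form a normal crossings divisor $E$, and $\mathcal F'\cap T_{X'}(-\log E)$ is locally generated by an elementary vector field.*

For a foliation of higher rank, Theorem B and Engel's theorem give a model on which every stalk contains an elementary vector field. We do not claim log canonical resolution in higher rank.

**Method.** Raising a weight can destroy admissibility, so the usual maximal contact argument does not apply. We replace a maximal contact element by Weierstrass polynomials of large degree and almost optimal value (§4). Their existence comes from a structure theorem for degree functions on graded rings (§3).

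The proof borrows several ideas:

- privileged coordinates from control theory [Bel, LM];
- chains of rational curves [Cam, KMM];
- differentiation in parameter directions [EKL];
- cobordant blow-ups [Wł].

Until §6, $k$ is an uncountable algebraically closed field of characteristic zero. Weight vectors are compared lexicographically unless stated otherwise.

## 2. Weightings

Let $R=k[[x_1,\dots,x_n]]$, with maximal ideal $\mathfrak m$. A set of vector fields is *transitive* if its values at the origin span the tangent space.

A *filtration* on a $k$-algebra is a function $v$ to $[0,\infty]$ with $v(0)=\infty$, $v(k^*)=0$ and
$$v(f+h)\ge\min(v(f),v(h)),\qquad v(fh)\ge v(f)+v(h),\qquad v(f^N)=Nv(f).$$
Units have value $0$. For a derivation $\theta$, we write $v(\theta)\ge a$ if $v(\theta f)\ge v(f)+a$ for all $f$.

We use the following spectral formula [Ber, Theorem 1.3.1].

> **(Sp)** For a submultiplicative non-archimedean seminorm on a commutative ring, $\lim_N|f^N|^{1/N}$ is the maximum of $p(f)$ over the multiplicative seminorms $p\le|\cdot|$.

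In particular, a filtration is the pointwise minimum of the valuations above it. Valuations may take the value $\infty$.

The weighting with coordinates $x$ and real weights $g_i\ge 0$ is
$$G\Big(\sum c_\alpha x^\alpha\Big)=\min_{c_\alpha\ne0}\langle g,\alpha\rangle .$$
Its weight vector lists the $g_i$ in non-increasing order. This vector depends only on $G$: for $c>0$, the image of $\{G\ge c\}$ in $\mathfrak m/\mathfrak m^2$ has dimension $\#\{i:g_i\ge c\}$. For any filtration $v$ on $R$,
$$v(x_i)\ge g_i\ \ \forall i\ \Longrightarrow\ v\ge G,\qquad v(\partial_i)\ge-g_i\ \ \forall i\ \Longrightarrow\ v\le G.\tag{2.1}$$
The first implication holds because $\{G\ge c\}$ is generated by monomials. The second holds because $\partial^\alpha f$ is a unit when $c_\alpha\neq0$.

**Lemma 2.1.** *If $u$ is a coordinate system with $G(u_i)\ge g_i$, then $G$ is the weighting with coordinates $u$ and weights $g$.*

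*Proof.* We have $G(\partial u_a/\partial x_b)\ge g_a-g_b$. Cramer's rule gives $G(\partial x_b/\partial u_a)\ge g_b-g_a$, so $G(\partial/\partial u_a)\ge-g_a$. Apply (2.1). ∎

For a set $\Xi$ of derivations of $R$, admissibility means $G(\Xi)\ge1$.

**Lemma 2.2.** *An admissible weighting exists if and only if all elements of $\Xi$ vanish at $0$ and their linear parts are simultaneously strictly triangular in some basis. In that case the least admissible weight vector $w(\Xi)$ exists and is rational.*

*Proof.* If $G$ is admissible, then $\Xi(R)\subset\mathfrak m$, and $\Xi$ strictly raises the induced filtration on $\mathfrak m/\mathfrak m^2$. Conversely, if $\Xi(x_i)\subset(x_1,\dots,x_{i-1})+\mathfrak m^2$ for all $i$, the weights $g_i=2n-i$ are admissible.

A coordinate change is described by countably many unknowns, including the inverse of its Jacobian determinant at $0$. Admissibility with given weights $g$ is a system of polynomial equations in these unknowns. If $g$ is a limit of admissible weight vectors, every finite subsystem is solvable. Since $k$ is uncountable and algebraically closed, the whole system is solvable.

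So the set of admissible weight vectors is closed, and it has a least element. That element is the lexicographic minimum of a rational polyhedron, because by Dickson's lemma only finitely many monomials matter. ∎

We call an admissible weighting with weights $w(\Xi)$ *optimal*.

**Lemma 2.3.** *Every family of sets $\Xi$ with finite $w(\Xi)$, in fixed dimension, has finitely many members $\Xi^1,\dots,\Xi^r$ such that each member has an admissible weighting with one of the weight vectors $w(\Xi^a)$. In particular, $w$ attains a maximum on every nonempty family.*

*Proof.* In optimal coordinates, attach to $\Xi$ the ideal of $k[x,e]$ generated by the $x^\alpha e_i$ for which $x^\alpha\partial_i$ occurs in $\Xi$. Antichains of monomial ideals are finite [Mac]. Hence the resulting family of ideals has finitely many maximal members, and each member lies in one of them. Weights satisfying the inequalities for a larger ideal satisfy those for a smaller one. ∎

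If $G$ has rational weights, its coordinates define a graded subring
$$S=k[[z]][x_l:g_l>0]\subset R,$$
where $z$ denotes the coordinates of weight zero. *Graded coordinates* are coordinates $u_l$ that are homogeneous of degree $g_l$. If $G$ is admissible, $\Xi_0$ denotes the set of degree one components of the elements of $\Xi$.

**Lemma 2.4.** *Let $G$ be admissible for $\Xi$. If weights $g'_l\ge 0$ on some graded coordinates are admissible for $\Xi_0$, then $(1-\epsilon)g+\epsilon g'$ is admissible for $\Xi$ for small $\epsilon>0$.*

*Proof.* Only finitely many monomials matter. Those of $g$-degree $1$ occur in $\Xi_0$. The others satisfy a strict inequality. ∎

The next lemma constructs privileged coordinates, allowing generators of positive degree.

**Lemma 2.5.** *Let $\mathfrak g^a$, $a\in\frac1M\mathbb Z$, be a decreasing family of vector spaces of derivations of $R$, with $[\mathfrak g^a,\mathfrak g^b]\subset\mathfrak g^{a+b}$. Suppose that their union is transitive and that $\mathfrak g^a(0)=0$ for $a>0$. Choose $\eta_i\in\mathfrak g^{-g_i}$ whose values at $0$ form a basis adapted to the subspaces $\mathfrak g^a(0)$.*

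*Then there is a weighting $H$ with weights $g_i$ such that $H(\mathfrak g^a)\ge a$ for all $a$. It is the largest filtration with this property. If the $\eta_i$ are homogeneous for a grading as above, then $H$ has homogeneous coordinates, of degrees $-\deg\eta_i$.*

*Proof.* Put $\ell_\alpha(f)=(\eta_1^{\alpha_1}\cdots\eta_n^{\alpha_n}f)(0)$. The map $f\mapsto\sum\ell_\alpha(f)y^\alpha/\alpha!$ is a ring homomorphism $R\to k[[y]]$. It is bijective on cotangent spaces, so it is an isomorphism. It is graded if the $\eta_i$ are homogeneous. Let $H$ give $y_i$ the weight $g_i$.

We claim that for $\theta_l\in\mathfrak g^{a_l}$, the functional $f\mapsto(\theta_1\cdots\theta_rf)(0)$ is a linear combination of the $\ell_\alpha$ with $\langle g,\alpha\rangle\le-\sum a_l$. Use induction on $r$. Modulo shorter words, we may permute the letters. Each $\theta\in\mathfrak g^a$ is a combination of the $\eta_i$ with $-g_i\ge a$ and of an element of $\mathfrak g^a$ vanishing at $0$. A letter of the last kind contributes zero when moved to the far left. This proves the claim.

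Thus $H(f)$ is the minimum of $-\sum a_l$ over all words with $(\theta_1\cdots\theta_rf)(0)\ne0$. Both assertions about $H$ follow. ∎

## 3. A structure theorem on graded rings

### 3.1. Statement

Let $S$ be graded as above by weights $g_1\ge\dots\ge g_n\ge0$ in $\frac1M\mathbb Z$. Let $S_i$ be the subring of elements not involving $x_1,\dots,x_i$, so that $S_0=S$. Put
$$\Theta_i=\bigoplus_{l>i}S_i\partial_l,\qquad \mathsf e=\sum g_lx_l\partial_l .$$
Fix $j\ge0$ such that $\mu=g_{j+1}>0$, with $g_j>\mu$ if $j>0$. Let $\Xi_0\subset\Theta_0$ be a set of homogeneous derivations of degree one.

A *degree function* is a map $\delta:S\setminus\{0\}\to\mathbb R_{\ge0}$, extended by $\delta(0)=-\infty$, such that
$$\delta(f+h)\le\max(\delta(f),\delta(h)),\qquad \delta(fh)\le\delta(f)+\delta(h),\qquad \delta(f^N)=N\delta(f),$$
and $\delta(f)\le\deg f$ for homogeneous $f$. A derivation $\theta$ *preserves* $\delta$ if $\delta(\theta f)\le\delta(f)$ for all $f$. We assume the following.

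- **(A)** For every graded coordinate system $u$, the set $\Xi_0$ and the $\partial/\partial u_l$ with $g_l\ge\mu$ generate a transitive Lie algebra.
- **(B)** $\Xi_0$ and $\mathsf e$ preserve $\delta$, and $\delta(\partial_lf)\le\delta(f)+g_1$ for all $l$ and $f$.
- **(C)** For $0\le i\le j$, each $\partial_l$ with $l>i$ and $g_l=g_{i+1}$ preserves $\delta$ on $S_i$.
- **(D)** For $1\le i\le j$ and $\epsilon>0$, there is a monic $P\in S_i[x_i]$, of some degree $N\ge1$, with $\delta(P)\le\epsilon N$.

Let $\Lambda\subset\mathfrak m/\mathfrak m^2$ be the space of linear parts of the homogeneous elements of $S_j$ of degree $\mu$ with $\delta\le0$.

**Theorem 3.1.** *There are graded coordinates and weights $0\le g'_l\le g_l$ on them, admissible for $\Xi_0$, such that at most $\dim\Lambda$ indices satisfy $g'_l=g_l=\mu$.*

We will show that $\delta$ is comparable to the degree in certain coordinates $y$, and then lower the weights of those coordinates. We use twice the following observation.

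> **(∗)** An ideal of $S$ that is stable under $\Xi_0$, $\mathsf e$ and the $\partial_l$ with $g_l\ge\mu$ is $0$ or $S$.

Indeed, a proper such ideal is homogeneous, so it lies in $\mathfrak m$. By (A), the order of any nonzero element can be lowered within the ideal, which is impossible.

### 3.2. Curves

A *curve* on $S_i$ is a $k$-algebra homomorphism $\gamma:S_i\to\kappa[\tau]$, for some field $\kappa\supset k$, such that
$$\deg\gamma(f)\le c\,\delta(f)$$
for a constant $c>0$ and all $f$. It is *constant* on a subring if it maps that subring into $\kappa$.

**Lemma 3.2.**

(a) *If $\theta\in\Theta_i$ preserves $\delta$ on $S_i$, then $\gamma^\theta(f)=\sum_m\gamma(\theta^mf)\zeta^m/m!$ is a curve over $\kappa((\zeta))$. Its kernel is $\{f:\theta^mf\in\ker\gamma\text{ for all }m\ge 0\}$.*

(b) *For $1\le i\le j$, every curve $\gamma$ on $S_i$ extends, after enlarging $\kappa$, to a curve on $S_{i-1}$ with kernel $(\ker\gamma)S_{i-1}$.*

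(c) *A curve on $S$ that is constant on $S_j$ is constant.*

*Proof.* Part (a) holds because $\deg\gamma(\theta^mf)\le c\delta(f)$ for all $m$. For (c), suppose $\gamma$ is constant on $S_i$ but $\gamma(x_i)$ is not constant. Then (D) gives $N\le\deg\gamma(P)\le c\epsilon N$, which is false for small $\epsilon$.

For (b), write $x=x_i$. Extend $\deg$ to an algebraic closure of $\kappa((1/\tau))$. On this field $d(\rho,\sigma)=\max(0,\deg(\rho-\sigma))$ is an ultrametric pseudodistance. For $f\in S_i[x]$ of degree $e$, let $|f|_\sigma$ be the largest degree of a coefficient of $(\gamma f)(\sigma+Z)$ as a polynomial in $Z$. Then
$$|f|_\sigma\le|f|_\rho+e\,d(\rho,\sigma).$$

Take $P$ as in (D), and let $\rho_1,\dots,\rho_N$ be the roots of $\gamma P$. By translation invariance,
$$\operatorname{Res}_Y(P(Y),f(Y+Z))=\operatorname{Res}_Y(P(x+Y),f(x+Y+Z)).$$
The left side lies in $S_i[Z]$. By (C), the Sylvester determinant on the right has coefficients with $\delta\le N\delta(f)+e\epsilon N$. Applying $\gamma$ and Gauss's lemma gives
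$$\frac1N\sum_l|f|_{\rho_l}\le c\,\delta(f)+ce\epsilon.\tag{3.1}$$

Put $\Delta(\sigma)=\frac1N\sum_l d(\sigma,\rho_l)=|P|_\sigma/N$. By (3.1) with $f=P$, some root $\rho$ has $\Delta(\rho)\le2c\epsilon$. So do its conjugates over $\kappa((1/\tau))$, which therefore lie within $4c\epsilon$ of $\rho$. Let $h\in\kappa[\tau]$ be the polynomial part of their average. Then $\Delta(h)\le6c\epsilon$, and (3.1) gives
$$|f|_h\le c\,\delta(f)+7ce\epsilon.\tag{3.2}$$

Given a second choice $(\epsilon',P',h')$, apply (3.2) to $P'$. This yields
$$d(h,h')\le\Delta'(h)+\Delta'(h')\le7c(\epsilon+\epsilon').$$
So $h-h'$ is constant when $\epsilon$ and $\epsilon'$ are small, and $|\cdot|_h$ is then independent of $\epsilon$. Letting $\epsilon\to0$ gives $|f|_h\le c\delta(f)$. The required extension, over $\kappa(Z)$, is $x\mapsto h+Z$. ∎

### 3.3. First integrals

For $0\le i\le j$ let $L_i=\operatorname{Frac}S_i$. Let $K_i\subset L_i$ be the field of functions on which every injective curve is constant. It contains $k[[z]]$ and is algebraically closed in $L_i$. By Lemma 3.2(a), it is stable under every element of $\Theta_i$ that preserves $\delta$ on $S_i$. By Lemma 3.2(b),
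$$K_i=K_{i-1}\cap L_i .$$
Put $d_i=\operatorname{trdeg}(L_i/K_i)$.

**Lemma 3.3.** *For $C\ge1$, the $K_i$-span of $\{f\in S_i:\delta(f)\le C\}$ has dimension $O(C^{d_i})$.*

*Proof.* Drop the index $i$. The $K$-variety $Y=\operatorname{Spec}K[S]$, where $K[S]\subset L$, is geometrically integral of dimension $d$. Let $\Omega\supset K$ be algebraically closed of infinite transcendence degree. Write $\langle a\rangle$ for the algebraic closure of $K(a)$ in $\Omega$.

An injective curve is defined over a finitely generated extension of $K$. Each $K$-embedding of that extension in $\Omega$ gives a map $\gamma:\mathbb A^1_\Omega\to Y_\Omega$. A *step* goes from $\gamma(\tau)$ to $\gamma(\tau')$, where $\tau,\tau'\in\Omega$ are algebraically independent over $K(\gamma)$. Both ends are generic points of $Y$ over $K$.

*We first show that a chain of steps joins two independent generic points.* Choose a chain from $q$ to $q'$ for which the locus $Y'$ of $q'$ over $\langle q\rangle$ has the largest possible dimension. Consider any step $(\gamma,\tau,\tau')$ from a point $q_0$ to $q$. After conjugating the chain over $\langle q\rangle$, we may assume that $q'$ is generic in $Y'$ over $\langle\gamma,\tau,\tau'\rangle$.

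The locus of $q'$ over $\langle q_0\rangle$ then contains $Y'$, and equals $Y'$ by maximality. So the field of definition of $Y'$ lies in
$$\langle q_0\rangle\cap\langle q\rangle\subset\langle\gamma,\tau\rangle\cap\langle\gamma,\tau'\rangle=\langle\gamma\rangle .$$
Let $a$ belong to this field of definition. Since $\operatorname{Aut}(\Omega/K(q))$ permutes the steps ending at $q$, all conjugates of $a$ over $K(q)$ lie in $\langle\gamma\rangle$. The coefficients of its minimal polynomial over $K(q)\cong L$ are therefore constant on $\gamma$.

Every injective curve occurs in a step ending at $q$, so these coefficients lie in $K$. Hence $Y'$ is defined over $\overline K$. It contains a generic point of $Y$, so $Y'=Y_\Omega$.

*We now bound multiplicities.* Fix this chain, say of length $r$. Let $V$ be the $K$-span of finitely many elements with $\delta\le C$. On the curves of the chain its elements have degree at most an integer $D=O(C)$. For a generic point $p$, let $V^m(p)\subset V\otimes_K\Omega$ consist of the functions vanishing to order at least $m$ at $p$.

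Derivations $\theta\in\operatorname{Der}_K\Omega$ act on the second factor. In terms of a transcendence basis $t$ of $L/K$,
$$\theta\big((\partial_t^\alpha f)(p)\big)=(\partial_t^\alpha\theta f)(p)+\sum_l\theta(t_l(p))\,(\partial_{t_l}\partial_t^\alpha f)(p),$$
and the values $\theta(t_l(p))$ are arbitrary. So, for $m\ge1$, we have $f\in V^{m+1}(p)$ if and only if $f$ and all $\theta f$ lie in $V^m(p)$.

For a step of the chain from $p$ to $p'$, the degree bound gives $V^{D+1}(p)\subset V^1(p')$. By induction, $V^{D+m}(p)\subset V^m(p')$. Hence $V^{rD+1}(q)\subset V^1(q')$. The space on the left is defined over $K(q)$, and $q'$ is generic over $\langle q\rangle$, so this space is zero. Thus $\dim V\le\binom{rD+d}{d}$. ∎

### 3.4. Regularity

Let $\mathcal N_i\subset\Theta_i$ be the module of derivations killing $K_i$. It is saturated of rank $d_i$, and its field of constants is $K_i$. It is normalized by the elements of $\Theta_i$ that preserve $\delta$ on $S_i$.

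Call a prime $\mathfrak p\subset S_i$ *regular* if $(\mathcal N_i)_{\mathfrak p}$ is a direct summand of $(\Theta_i)_{\mathfrak p}$. Primes of height at most one are regular. At a regular prime there are $d=d_i$ variables $y_1,\dots,y_d$ among the $x_l$, and a basis $\eta_a$ of $(\mathcal N_i)_{\mathfrak p}$ dual to them. The $\eta_a$ commute. They define the *formal leaf*
$$\varphi:S_i\to\kappa(\mathfrak p)[[\zeta_1,\dots,\zeta_d]],\qquad\varphi(f)=\sum_\alpha(\eta^\alpha f)(\mathfrak p)\,\zeta^\alpha/\alpha!.$$

**Lemma 3.4.** *There is a constant $c$ with the following property. If $\varphi(f)$ is a polynomial of degree $N$ in $\zeta_1$ over $\kappa(\mathfrak p)[[\zeta_2,\dots,\zeta_d]]$, then $N\le c\,\delta(f)$.*

*Proof.* Assume $N\ge1$, and take an integer $C\ge\max(1,\delta(f))$. Consider the $N^2(NC)^{d-1}$ elements
$$f^by_1^ay_2^{\alpha_2}\cdots y_d^{\alpha_d},\qquad 0\le a,b<N,\quad 0\le\alpha_l<NC.$$
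Their images under $\varphi$ are linearly independent, because the $\zeta_1$-degrees $bN+a$ are distinct. So the matrix of their $\eta$-derivatives has a nonzero maximal minor, and the elements are independent over $K_i$.

They have $\delta=O(NC)$. Lemma 3.3 gives $N^2(NC)^{d-1}=O((NC)^d)$, that is, $N=O(C)$. Apply this to large powers of $f$. ∎

**Lemma 3.5.** *All primes of $S_0,\dots,S_j$ are regular. For $1\le i\le j$ we have $d_{i-1}=d_i$, and each element of $\mathcal N_i$ extends uniquely to an element $\eta$ of $\mathcal N_{i-1}$. This extension satisfies $\eta(x_i)\in S_i$.*

*Proof.* Fix $1\le i\le j$.

*Transversality.* Let $\mathfrak p\subset S_{i-1}$ be regular, and suppose that $\partial_i(\mathfrak p)\in\mathcal N_{i-1}(\mathfrak p)$. Then we may take $y_1=x_i$. The brackets $[\partial_i,\eta_a]$ lie in $(\mathcal N_{i-1})_{\mathfrak p}$ and kill all the $y_b$, so they vanish.

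Thus $\theta=\eta_1-\partial_i$ commutes with all $\eta_a$ and vanishes at $\mathfrak p$. For $f\in S_i$ we get $\partial_{\zeta_1}\varphi(f)=\varphi(\theta f)=0$. So the polynomial $P$ of (D) has degree $N$ in $\zeta_1$ on the leaf. For small $\epsilon$ this contradicts Lemma 3.4. Hence
$$\partial_i(\mathfrak p)\notin\mathcal N_{i-1}(\mathfrak p)\quad\text{at every regular prime }\mathfrak p.\tag{3.3}$$
We can therefore always choose the $y_a$ in $S_i$. Then the $\eta_a$ commute with $\partial_i$, so their coefficients lie in $L_i$.

*The generic point.* By (3.3), some element of $K_{i-1}$ depends on $x_i$. Let $Q\in L_i[x_i]$ be a monic irreducible factor of its numerator or denominator. Then $Q$ divides $\eta_aQ$, which has smaller degree. So $\eta_aQ=0$ and $Q\in K_{i-1}$.

Differentiating repeatedly in $x_i$ gives $x_i-h\in K_{i-1}$ for some $h\in L_i$. Hence $K_{i-1}=K_i(x_i-h)$ and $d_{i-1}=d_i$. The unique rational extension of $\eta\in\mathcal N_i$ that kills $K_{i-1}$ is $\eta+\eta(h)\partial_i$.

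*Comparison of regular loci.* Let $\mathfrak q=\mathfrak p\cap S_i$. If $\mathfrak p$ is regular, the coefficients of the $\eta_a$ lie in $(S_{i-1})_{\mathfrak p}\cap L_i=(S_i)_{\mathfrak q}$. So $\mathfrak q$ is regular.

Next, suppose that $\eta\in\mathcal N_i$ and that $\eta(h)$ has a pole of order $e>0$ along a prime element $\pi$ of the factorial ring $S_i$. Then $\pi^e(\eta+\eta(h)\partial_i)$ contradicts (3.3) at the height one prime $\pi S_{i-1}$. So $\eta(h)\in S_i$. In particular, if $\mathfrak q$ is regular, so is $\mathfrak p$.

*Conclusion.* Let $I_i\neq0$ be the radical ideal of the non-regular locus in $S_i$. We have shown that $I_0=I_iS$. A derivation normalizing $\mathcal N_i$ preserves the Fitting ideals of $\Theta_i/\mathcal N_i$, and hence preserves $I_i$. By (B), (C) and (∗), we get $I_0=S$. ∎

### 3.5. Splitting

**Lemma 3.6.** *There are graded coordinates $u$, with $u_i\in x_i+S_i$ for $i\le j$ and $u_l\in S_j$ for $l>j$, and a set $y$ of these coordinates lying in $S_j$ and having positive weight, with the following property. If $A\subset S$ is the subring of elements independent of $y$, then*
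$$S=A[y],\qquad A=\{\delta\le0\},\qquad \deg_yf\le c\,\delta(f).$$

*Proof.* The module $\mathcal N_j$ is graded, and a homogeneous determinant that is nonzero at the origin is a unit. So $\mathcal N_j$ has a global homogeneous basis $\eta_a$ dual to variables $y_a$. These have positive weight, since $\mathcal N_j$ kills $z$. Extend the $\eta_a$ to $S$ by Lemma 3.5. They commute and have negative degree, so they are locally nilpotent.

Let $A=S\cap K_0$ be their common kernel. Then $S=A[y]$, and the retraction $y\mapsto0$ is
$$\rho(f)=\sum_\alpha(-y)^\alpha\eta^\alpha f/\alpha!.$$
As coordinates take the $y_a$ and the images under $\rho$ of the other $x_l$. They have the stated triangular form, and $S_j=A_j[y]$, where $A_j=A\cap S_j$. Lemma 3.4 at the zero ideal, applied to each $y_a$, gives $\deg_yf\le c\delta(f)$. It remains to show that $\delta\le0$ on $A$.

Suppose not. Let $b>0$ be the maximum of $\delta(u_l)/g_l$ over the coordinates of $A$ of positive weight. Then $\delta\le b\deg$ on homogeneous elements of $A$. Those with $\delta<b\deg$ span an ideal. This ideal contains no power of a maximizing $u_l$, so it lies in a prime $\mathfrak q$ that avoids $u_l$.

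Write $f_a$ for the degree $a$ component of $f$. Since $\mathsf e$ preserves $\delta$, we have $\delta(f_a)\le\delta(f)$. So the nonconstant homomorphism
$$A\to\kappa(\mathfrak q)[\tau],\qquad f\mapsto\sum_af_a(\mathfrak q)\,\tau^{Ma},$$
sends $f$ to a polynomial of degree at most $M\delta(f)/b$. By (B) and the bound on $\deg_y$, we have $\delta(\rho f)=O(\delta(f))$. Composing with $\rho$ therefore gives a curve on $S$. By Lemma 3.2(c), it is not constant on $A_j$.

Among the curves on $S$ that are not constant on $A_j$, choose $\gamma$ with minimal kernel $\mathfrak p$. Let $0\le i\le j$, and let $\theta\in\Theta_i$ preserve $\delta$ on $S_i$. Extend $(\gamma|_{S_i})^\theta$ to $S$ by Lemma 3.2(b). The result is not constant on $A_j$. Its kernel is $\theta$-stable and contained in $\mathfrak p$, so it equals $\mathfrak p$.

By (∗), $\mathfrak p=0$. Thus an injective curve is not constant on $A_j\subset K_0$, contrary to the definition of $K_0$. ∎

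### 3.6. Proof of Theorem 3.1

Let $\mathfrak a\subset\Theta_0$ be the graded Lie algebra of derivations preserving $\delta$. It contains $\Xi_0$ and $\mathsf e$, and it preserves $A$.

For $i\le j$ we have $\delta(u_i)=0$, and $\partial_i$ preserves $\delta$ on $S_{i-1}=S_i[u_i]$. By Taylor's formula, the value of $\delta$ on a polynomial in $u_1,\dots,u_j$ over $S_j$ is the maximum of its values on the coefficients. So $\partial/\partial u_i\in\mathfrak a$ for $i\le j$.

If $g_l=\mu$, the restriction of $\partial/\partial u_l$ to $S_j$ is a $k[[z]]$-combination of the $\partial_m$ with $g_m=\mu$. So $\partial/\partial u_l\in\mathfrak a$ as well. By (A), $\mathfrak a$ is transitive.

Let $\mathfrak b\subset\mathfrak a$ be the ideal of derivations killing $A$. It has no elements of degree less than $-\mu$. Its component $\mathfrak b_{-\mu}$ contains $\partial/\partial y_a$ for each $y_a$ of weight $\mu$. Let $\mathfrak i$ be the ideal of $\mathfrak a$ generated by $\mathfrak b_{-\mu}$. We have $[\mathfrak a_{\le0},\mathfrak b_{-\mu}]\subset\mathfrak b_{-\mu}$. By Poincaré–Birkhoff–Witt, $\mathfrak i$ is therefore generated by $\mathfrak b_{-\mu}$ as a module over $\mathfrak a_{>0}$.

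The stabilizer of $\mathfrak m\cap A$ in $\mathfrak a$ contains $\mathsf e$, $\mathfrak a_{>0}$ and $\mathfrak b$. It acts on $S/(\mathfrak m\cap A)S=k[y]$. Let $\mathfrak s$ be its image in $\operatorname{Der}k[y]$. The image $V$ of $\{\delta\le\mu\}$ in $k[y]$ is finite dimensional, is $\mathfrak s$-stable, and contains $y$. So $\mathfrak s$ is finite dimensional.

Choose a graded Levi decomposition $\mathfrak s=\mathfrak l\oplus\mathfrak r$. This is possible because a reductive group of automorphisms preserves some Levi factor [Mos]. Evaluation at the origin is a vector of $V^*$ killed by $\mathfrak l_{\ge0}$. Since $\mathfrak l_{\ge0}$ contains a Borel subalgebra of $\mathfrak l$, this vector is killed by $\mathfrak l$. So all elements of $\mathfrak l$ vanish at the origin.

Derivations of $k[y]$ of degree $-\mu$ have constant coefficients. Hence $\mathfrak l_{-\mu}=0$, and
$$\mathfrak s_{-\mu}=[\mathsf e,\mathfrak r_{-\mu}]\subset[\mathfrak s,\mathfrak r].$$
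The ideal $[\mathfrak s,\mathfrak r]$ is nilpotent, and it contains the image of $\mathfrak i$.

Put $\mathfrak c^0=\mathfrak a$, $\mathfrak c^1=\mathfrak i$, and $\mathfrak c^{N+1}=[\mathfrak i,\mathfrak c^N]$ for $N\ge1$. We have shown that some $\mathfrak c^{N_0}$ vanishes at the origin. Fix a rational number $0<\epsilon<1/(MN_0)$. Let $\mathfrak g^a$ be the span of the homogeneous $\theta\in\mathfrak c^N$, for all $N\ge 0$, with
$$\deg\theta+\epsilon N\ge a.$$

Suppose such a $\theta$ does not vanish at the origin. If $N=0$, then $\deg\theta\le0$. If $N\ge1$, then $N<N_0$, and $\deg\theta\le-1/M$ because $\theta$ kills $A$. Hence $\mathfrak g^a(0)=0$ for $a>0$.

Apply Lemma 2.5 with homogeneous $\eta_i$. It gives graded coordinates and weights $g'_l\le g_l$. These are admissible for $\Xi_0\subset\mathfrak g^1$. Since $\mathfrak b_{-\mu}\subset\mathfrak g^{-\mu+\epsilon}$, the number of weights $\mu$ that are not lowered is at most the number of coordinates of weight $\mu$ outside $y$. The linear parts of those coordinates are independent elements of $\Lambda$. ∎

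## 4. Rigidity of the optimal weighting

Let $t$ be a finite, possibly empty, set of parameters. Put
$$\tilde R=R[[t]],\qquad \tilde R_i=k[[x_{i+1},\dots,x_n,t]].$$
Let $\tilde\Xi\subset\bigoplus_l\tilde R\,\partial_l$, and let $\Xi$ be its restriction to $t=0$. Assume that $w=w(\Xi)$ is finite. We regard a weighting on $R$ as a filtration on $\tilde R$ by first setting $t=0$.

A filtration $v$ has *type* $(g_1,\dots,g_r)$, where $g_1\ge\dots\ge g_r\ge0$, if
$$v(J)\ge v(f_1)+\dots+v(f_l)-(g_1+\dots+g_l)$$
for all $l\le r$, all $f_1,\dots,f_l$, and every $l\times l$ minor $J$ of $(\partial f_a/\partial x_b)$. This condition is independent of the coordinates $x$. It is preserved by taking the minimum of two filtrations. A weighting with weights $g$ has type $g$.

For $w_i>0$, call $x_i$ a *contact variable* for $v$ if, for every $\epsilon>0$, there is a Weierstrass polynomial $P\in\tilde R_i[x_i]$, of some degree $N\ge1$, with
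$$v(P)\ge N(w_i-\epsilon).\tag{4.1}$$

**Theorem 4.1.** *Let $F$ be an optimal weighting for $\Xi$, with coordinates $x$. Let $v$ be a filtration on $\tilde R$ with $v(\tilde\Xi)\ge1$, of type $g=(g_1,\dots,g_n)\le w$. Then:*

(a) *$g=w$.*

(b) *Every $x_i$ with $w_i>0$ is a contact variable for $v$.*

(c) *If there are no parameters, then $v=F$.*

### 4.1. Eliminating contact variables

**Lemma 4.2.** *Let $v$ have type $(g_1,\dots,g_r)$, and let $i<r$. Suppose that $g_l=w_l$ and that $x_l$ is a contact variable for each $l\le i$. Then $v|_{\tilde R_i}$ has type $(g_{i+1},\dots,g_r)$.*

*Proof.* By induction we may assume $i=1$. Let $J$ be an $l\times l$ minor for $f_1,\dots,f_l\in\tilde R_1$. Then $J\partial_1f$ is a minor for $f,f_1,\dots,f_l$. Hence
$$v(J\partial_1)\ge\sum_a v(f_a)-(g_1+\dots+g_{l+1}).$$
Apply this to $(J\partial_1)^NP=N!\,J^N$, divide by $N$, and let $\epsilon\to0$. ∎

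For the rest of this subsection, $G$ is a weighting with coordinates $x$ and weights in $\frac1M\mathbb Z$. We assume that $v\le G$ and that $v(\partial_l)\ge-w_1$ for all $l$.

**Lemma 4.3.** *If $x_i$ is a contact variable and $G(x_i)=w_i$, then $P$ in (4.1) can be chosen with $G(P)=Nw_i$.*

*Proof.* We have $G(P)\ge N(w_i-\epsilon)$. Apply to $P$ the product of the operators $(\mathsf e-a)/(Nw_i-a)$ over all $a\in\frac1M\mathbb Z$ with $N(w_i-\epsilon)\le a<Nw_i$. The result is a Weierstrass polynomial of degree $N$ and $G$-value $Nw_i$. There are at most $M\epsilon N$ factors, and each lowers $v$ by at most $w_1$. ∎

We now measure the gap between $G$ and $v$. For a nonzero homogeneous $f\in S_i$ of degree $a$, a *lift* of $f$ is an element $\tilde f\in\tilde R_i$ with $G(\tilde f-f)>a$. Put
$$\delta_i^\circ(f)=a-\sup_{\tilde f}v(\tilde f)\in[0,a].$$
For general $f$, take the maximum over its homogeneous components. Then $\exp\delta_i^\circ$ is a submultiplicative non-archimedean norm. By (Sp),
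$$\delta_i(f)=\lim_N\delta_i^\circ(f^N)/N$$
is a degree function on $S_i$.

Bounds for derivations pass from $\delta_i^\circ$ to $\delta_i$:
$$\delta_i^\circ(\theta f)\le\delta_i^\circ(f)+c\ \ \forall f\quad\Longrightarrow\quad\delta_i(\theta f)\le\delta_i(f)+c\ \ \forall f.\tag{4.2}$$
To see this, take a multiplicative seminorm $p\le\exp\delta_i^\circ$ and a number $c'>c$. The Gauss seminorm $\|\sum a_m\zeta^m\|=\max_m p(a_m)e^{-mc'}$ is multiplicative on series whose terms tend to zero. Thus
$$\big(p(\theta f)e^{-c'}\big)^N\le\|e^{\zeta\theta}f\|^N=\|e^{\zeta\theta}(f^N)\|\le\exp\delta_i^\circ(f^N),$$
and (Sp) gives (4.2). In particular $\mathsf e$ preserves $\delta_i$, so $\delta_i$ is determined by its values on homogeneous elements.

**Lemma 4.4.** *Suppose that $x_i$ is a contact variable, that $G(x_i)=w_i$, and that $v(\partial_i)\ge-w_i$ on $\tilde R_{i-1}$. Then $\delta_i=\delta_{i-1}|_{S_i}$.*

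*Proof.* Clearly $\delta_{i-1}\le\delta_i$ on $S_i$. Write $x=x_i$ and $\lambda=w_i$. Let $f\in S_i$ be homogeneous of degree $a$, with a lift $\tilde f\in\tilde R_{i-1}$. Take $P$ as in Lemma 4.3. Let $h\in\tilde R_i$ be the determinant of multiplication by $\tilde f$ on $\tilde R_{i-1}/(P)$.

Weierstrass division by $P$ does not lower $G$. In the basis $1,\dots,x^{N-1}$, the matrix of $\tilde f$ therefore differs from $f\cdot\mathrm{Id}$ by a matrix whose $(c,b)$ entry has $G$-value greater than $a+(b-c)\lambda$. So $h$ is a lift of $f^N$.

Let $\nu\ge v$ be a valuation on $\tilde R_{i-1}$. Extend it to an algebraic closure of $\operatorname{Frac}(\tilde R_{i-1}/\nu^{-1}(\infty))$. Let $Z_1,\dots,Z_N$ be the roots of $P(x+Z)$, and put $d_l=\lambda-\min(\lambda,\nu(Z_l))$. The coefficient of $Z^b$ in $P(x+Z)$ has value at least $v(P)-b\lambda$. By Gauss's lemma, $\sum_l d_l\le\epsilon N$.

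Fix an integer $e\ge a/\lambda$. Modulo $P(x+Z)$ we can write
$$\tilde f(x+Z)=\sum_{b<e}\frac{\partial_x^b\tilde f}{b!}Z^b+Z^eQ(Z),\qquad Q\in\tilde R_{i-1}[Z].$$
Since $\nu(Z_l)\ge0$ and $v(\tilde f)\le a$, the right side has $\nu$-value at least $v(\tilde f)-ed_l$ at $Z=Z_l$. The product of these $N$ elements is $h$. By (Sp),
$$v(h)\ge Nv(\tilde f)-e\epsilon N .$$

Thus $\delta_i(f)\le a-v(\tilde f)+e\epsilon$, and so $\delta_i(f)\le\delta^\circ_{i-1}(f)$. Apply this to the powers of $f$. ∎

### 4.2. Constructing contact variables

Give every weight vector an $(n+1)$st entry $0$. Call $j$ a *break* if $j=0$ or $w_j>w_{j+1}$.

**Proposition 4.5.** *Let $r>0$ be a break. Let $G$ be an admissible weighting with coordinates $x$ and rational weights $g$, such that $g_i=w_i$ for $i\le r$ and $g_{r+1}<w_r$. If $v$ has type $(w_1,\dots,w_r)$ and $v(\tilde\Xi)\ge1$, then $x_1,\dots,x_r$ are contact variables for $v$.*

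*Proof.* Replace $v$ by $\min(v,G)$. Let $j$ be the preceding break, and put $\mu=w_{j+1}=\dots=w_r$. By induction on the break, $x_1,\dots,x_j$ are contact variables.

*Step 1: enlarging $G$.* Let $M$ be a common denominator of the $g_i$, and put
$$b=(w_1,\dots,w_j,\mu,\dots,\mu).$$
Consider the admissible weightings $G'\ge G$ whose weights lie in $\frac1M\mathbb Z$ and are componentwise at most $b$. Choose one whose weights $g'$ have the largest sum.

Its first $r$ weights are $w_1,\dots,w_r$. By Lemma 2.1, we can complete $x_1,\dots,x_r$ to coordinates for $G'$. Setting $x_1=\dots=x_r=0$ in the remaining coordinates changes them by elements of $G'$-value at least $\mu$. So we may take the remaining coordinates $x'_{r+1},\dots,x'_n$ in $k[[x_{r+1},\dots,x_n]]$. This leaves the rings $\tilde R_i$ unchanged for $i\le r$.

Form $S$, $\Xi_0$ and $\delta_i$ using $G'$ and these coordinates. Put $\delta=\delta_0$.

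*Step 2: the hypotheses of Theorem 3.1.* Let $u$ be graded coordinates. Give the elements of $\Xi$ the mark $1$, and give $\partial/\partial u_l$ the mark $-b_l$. Let $\mathfrak g^a$ be spanned by the Lie monomials of total mark at least $a$. Then $G'(\mathfrak g^a)\ge a$.

Lemma 2.5 gives an admissible weighting $H\ge G'$, with weights in $\frac1M\mathbb Z$ bounded by $b$. By maximality its weights are $g'$. Comparing dimensions, $\mathfrak g^{-c}(0)$ is the span of the $\partial/\partial u_l$ with $g'_l\le c$.

Choose an element of $\mathfrak g^{-g'_l}$ with value $\partial/\partial u_l$ at $0$. Its component of degree $-g'_l$ has the same value at $0$. This component lies in the Lie algebra generated by $\Xi_0$ and the $\partial/\partial u_m$ with $g'_m\ge\mu$. This proves (A).

By Lemma 4.2, $v(\partial_l)\ge-w_{i+1}$ on $\tilde R_i$ for $i\le j$ and $l>i$. By Lemma 4.4, $\delta_i=\delta|_{S_i}$ for $i\le j$. Conditions (B) and (C) now follow by applying the derivations to lifts and using (4.2). For (D), take the initial forms of the polynomials in Lemma 4.3.

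*Step 3: the space $\Lambda$.* Theorem 3.1 and Lemma 2.4 give weights that are admissible for $\Xi$ and componentwise at most $b$. At most $\dim\Lambda$ of their entries after the $j$th are equal to $\mu$. Minimality of $w$ forces
$$\dim\Lambda\ge r-j .$$

Let $f\in S_j$ be homogeneous of degree $\mu$, with $\delta(f)=0$. Suppose its linear part involves $x'_l$ for some $l>r$. For any $\epsilon>0$, some power $f^N$ has a lift $h$ with
$$G(h)\ge v(h)\ge N(\mu-\epsilon).$$
On the $x'_l$-axis, $h$ has order exactly $N$. The coordinates $x_1,\dots,x_r$ vanish on this axis, so $h$ contains a monomial of total degree at most $N$ in $x_{r+1},\dots,x_n$. Hence $G(h)\le Ng_{r+1}$. This is a contradiction for small $\epsilon$.

Therefore $\Lambda$ is the span of $x_{j+1},\dots,x_r$.

*Step 4: conclusion.* Inverting a matrix over $k[[z]]$, we obtain homogeneous elements $f_i\in x_i+S_r$ with $\delta(f_i)=0$, for $j<i\le r$.

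Suppose that $x_1,\dots,x_{i-1}$ are contact variables. Lemmas 4.2 and 4.4 give $\delta_{i-1}(f_i)=0$. So some $f_i^N$ has a lift $h\in\tilde R_{i-1}$ with $v(h)\ge N(\mu-\epsilon)$. This lift has order $N$ on the $x_i$-axis. Weierstrass preparation changes it by a unit into a polynomial satisfying (4.1). Thus $x_i$ is a contact variable, and induction on $i$ finishes the proof. ∎

### 4.3. Proof of Theorem 4.1

(a) Suppose $g\neq w$. Let $i$ be the first index with $g_i<w_i$, and let $r$ be the first break with $r\ge i$. Then $g_l\le w_l$ for all $l\le r$, so $v$ has type $(w_1,\dots,w_r)$. By Proposition 4.5 with $G=F$, the variables $x_1,\dots,x_r$ are contact variables.

Lemma 4.2 gives $v(\partial_i)\ge-g_i$ on $\tilde R_{i-1}$. Hence
$$0=v(\partial_i^NP)\ge N(w_i-\epsilon-g_i),$$
which is false for small $\epsilon$.

(b) Apply Proposition 4.5 to the last break $m$, which is the number of positive $w_i$.

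(c) Apply (b) and Lemma 4.3 to $\min(v,F)$. For $i\le m$ this gives
$$P=x_i^N+\sum_{l\ge1}c_lx_i^{N-l},\qquad c_l\in\tilde R_i,\quad F(c_l)\ge lw_i,$$
satisfying (4.1). We prove that $v(x_i)\ge w_i$ by descending induction on $i$. The induction hypothesis and (2.1) give $v(c_l)\ge lw_i$. If $v(x_i)<w_i-\epsilon$, solving for $x_i^N$ gives $v(x_i^N)>Nv(x_i)$, which is impossible. So $v\ge F$.

For $l\le m$, the derivative $\partial_lf$ is a Jacobian minor of $x_1,\dots,x_m$ with $x_l$ replaced by $f$. For $l>m$, it is a minor of $x_1,\dots,x_m,f$. In both cases the type inequality gives $v(\partial_l)\ge-w_l$. By (2.1), $v\le F$. ∎

**Corollary 4.6.** *The optimal weighting $F$ is unique. The corresponding set of initial forms satisfies $w(\Xi_0)=w(\Xi)$.*

*Proof.* Uniqueness is Theorem 4.1(c).

Since $F$ is admissible for $\Xi_0$, we have $w'=w(\Xi_0)\le w$. The optimal weighting $F'$ of $\Xi_0$ is unique, so it is invariant under the $\mathbb G_m$-action defined by the grading. Its ideals therefore contain the homogeneous components of their elements. By Lemma 2.1, $F'$ can be defined using graded coordinates.

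Lemma 2.4 then gives an admissible weight vector for $\Xi$ whose partial sums are at most those of $(1-\epsilon)w+\epsilon w'$. So $w'<w$ would contradict the minimality of $w$. ∎

## 5. The center and its blow-up

Let $X$ be a smooth $k$-variety, or a complex manifold with $k=\mathbb C$. Let $\Xi\subset T_X$ be as in Theorem B. We work with closed points, and write $F_p$ for the optimal weighting on $\hat{\mathcal O}_p$.

**Lemma 5.1.** *Suppose that each point $q$ of a set $\Sigma\subset X$ carries an admissible weighting $G_q$, all with the same weight vector $g\in(\frac1M\mathbb Z)^n$. Let $p\in\overline\Sigma$, and define*
$$I_a=\{f\in\mathcal O_p:G_q(f)\ge a\text{ for all }q\in\Sigma\text{ near }p\}.$$
*Then $v(f)=\sup\{a:f\in I_a\hat{\mathcal O}_p\}$ is a filtration on $\hat{\mathcal O}_p$ of type $g$, and $v(\Xi)\ge1$.*

*Proof.* We have $I_aI_b\subset I_{a+b}$, and $I_a$ is a proper ideal for $a>0$. The graded algebra $\bigoplus_a I_a/I_{a+1/M}$, with $a\in\frac1M\mathbb Z_{\ge0}$, is reduced. Since $\mathcal O_p$ is excellent, the map $\mathcal O_p\to\hat{\mathcal O}_p$ is regular. So this algebra remains reduced after base change, which gives $v(f^N)=Nv(f)$.

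The inequalities for $\Xi$ and for Jacobian minors hold on the ideals $I_a$, because they hold for every $G_q$. They extend to $I_a\hat{\mathcal O}_p$ by the Leibniz rule. For $\Xi$ one uses $\Xi(\mathcal O_p)\subset I_1$. For minors one uses Laplace expansion and the inequalities for smaller minors. ∎

**Proposition 5.2.** *Every $p$ has a neighbourhood on which $w\ge w(p)$. If $w(p)$ is finite with $m$ positive entries, there are local coordinates $x$ at $p$ such that, near $p$,*
$$\{w=w(p)\}=\{x_1=\dots=x_m=0\}.$$
*At every point $q$ of this locus, $F_q$ has coordinates $x_i-x_i(q)$ and weights $w(p)$.*

*Proof.* By Lemma 2.2, $w$ is finite exactly where $\Xi$ vanishes and all products of $n$ linear parts are zero. This is a closed condition. So assume that $w(p)=(w_1,\dots,w_n)$ is finite.

By Lemma 2.3, the set $\{w<w(p)\}$ is a finite union of sets $\Sigma$, on each of which a fixed rational vector $g<w(p)$ is admissible. By Lemma 5.1 and Theorem 4.1(a), $p$ lies in none of their closures.

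Now apply Lemma 5.1 to $Z=\{w=w(p)\}$ and its optimal weightings. By Theorem 4.1(c),
$$I_a\hat{\mathcal O}_p=\{F_p\ge a\}.$$
So there are coordinates $x_i\in\mathcal O_p$ with $x_i\in I_{w_i}$. For $q\in Z$ near $p$, the functions $x_1,\dots,x_m$ vanish at $q$, and Lemma 2.1 shows that $F_q$ has the stated form.

Conversely, let $\mathcal J_a$ be generated by the monomials in $x_1,\dots,x_m$ of weight at least $a$. The inclusions $\Xi(x_i)\subset\mathcal J_{w_i+1}$ hold in $\hat{\mathcal O}_p$, hence near $p$. So the weights $w(p)$ are admissible at all nearby points of $\{x_1=\dots=x_m=0\}$. These points therefore lie in $Z$. ∎

It follows that $w$ attains a minimum $w^*$. In the analytic case we first shrink $X$ around the given compact set.

Suppose that $w^*=(w_1,\dots,w_n)$ is finite. Then $Z=\{w=w^*\}$ is closed and smooth, and it has positive codimension because $\Xi\neq0$. The ideals $\mathcal J_a$ glue to
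$$\mathcal J_a=\{f:F_q(f)\ge a\text{ for all }q\in Z\}.$$
This is the *canonical center*.

Let $N$ be the least positive integer for which all $a_i=Nw_i$ are integers. Following [Wł], put
$$B=\operatorname{Spec}_X\bigoplus_{l\in\mathbb Z}\mathcal J_{l/N}\,s^{-l}.$$
Locally $B$ is smooth with coordinates $x'_1,\dots,x'_m,x_{m+1},\dots,x_n,s$, where $x_i=s^{a_i}x'_i$. Let $B_+$ be the complement of $\{x'=0\}$. The weighted blow-up is
$$X'=[B_+/\mathbb G_m].$$
It is a smooth Deligne–Mumford stack, proper over $X$ and isomorphic to $X$ outside $Z$ [ATW]. Its exceptional divisor is $E=\{s=0\}$.

Extend $\xi\in\Xi$ by $\xi(s)=0$. By admissibility, $\xi_B=s^{-N}\xi$ is regular on $B$. The sheaf $\Xi_B$ generated by these fields is $\mathbb G_m$-stable.

Take an étale chart $U\to X'$ over which the torsor $B_+$ is $U\times\mathbb G_m$. We can write $s=\sigma u$, where $u$ is the coordinate on $\mathbb G_m$ and $\sigma$ defines $E$ on $U$. The field
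$$\xi'=\sigma^{-N}\xi=u^N\xi_B$$
is regular and $\mathbb G_m$-invariant, and it kills $s$. So it induces a regular field on $U$, and
$$\xi'(\sigma)=h\sigma,\qquad\xi'(u)=-hu,\qquad h\in\mathcal O(U).\tag{5.1}$$
The induced fields generate the *controlled transform* $\Xi'\subset T_{X'}(-\log E)$.

**Proposition 5.3.** *The sheaf $\Xi'$ has $w>w^*$ at every point of $X'$.*

*Proof.* This is clear outside $E$. Suppose that a point $q'\in E$, lying over $p\in Z$, has an optimal weighting $F'$ with weights $g\le w^*$.

Since $F'$ is a valuation, (5.1) gives
$$F'(h)=F'(\xi'\sigma)-F'(\sigma)\ge1 .$$
Giving $u-1$ the weight $0$ therefore extends $F'$ to an admissible weighting for $\Xi_B$ at a point $q\in B_+$ over $q'$. Its weight vector is $(g,0)$. By equivariance, every point of the orbit $\Sigma=\mathbb G_m\cdot q$ has such a weighting.

The closure of $\Sigma$ is a curve through the point $o$ over $p$ given by $x'=s=0$. Lemma 5.1 produces a filtration $v$ on
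$$\hat{\mathcal O}_{B,o}=k[[x'_1,\dots,x'_m,x_{m+1},\dots,x_n,s]].$$
Treat $s$ as a parameter. Then $v$ has type $g$, and $v(\Xi_B)\ge1$. The restrictions of the $\xi_B$ to $s=0$ are the initial forms $\Xi_0$ for $F_p$. By Corollary 4.6, the weights $w^*$ on the displayed coordinates other than $s$ are optimal for them.

By Theorem 4.1(b), each $x'_i$ is a contact variable for $v$. Choose corresponding Weierstrass polynomials $P_i$ with $v(P_i)>0$. By the construction of $v$, they lie in the ideal of $\overline\Sigma$ in $\hat{\mathcal O}_{B,o}$. So do $s,x_{m+1},\dots,x_n$. Together these elements generate an ideal primary to the maximal ideal. This is impossible, because $\overline\Sigma$ is a curve. ∎

## 6. Proofs of the main results

**Theorem B.** Part (1) is Lemma 2.2 and Corollary 4.6. Parts (2) and (3) are Propositions 5.2 and 5.3. Part (4) follows from Lemma 2.3.

The invariant and the optimal weighting depend only on the completed local ring and on $\Xi$. So the construction commutes with étale morphisms, and it descends to Deligne–Mumford stacks and complex orbifolds.

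Over an arbitrary field $k_0$ of characteristic zero, extend scalars to an uncountable algebraically closed field $k$. The ideals $\mathcal J_a$ are invariant under $\operatorname{Aut}(k/k_0)$, so they descend to $k_0$. Enlarging $k$ does not change the solvability of the equations in Lemma 2.2. Hence the result is independent of $k$ and commutes with field extensions. ∎

**Theorem A.** Blow up the canonical center of $\mathcal F$. The induced foliation $\mathcal F'$ contains the controlled transform, and enlarging a sheaf cannot decrease $w$. So the minimum of $w$ strictly increases.

By Theorem B(4), after finitely many steps $w=\infty$ everywhere. By Lemma 2.2, every local generator is then elementary. Each center lies in $\{w<\infty\}$, which is the non-log-canonical locus.

In the analytic case, work at each step near the preimage of the compact set. This preimage is compact because the blow-ups are proper. ∎

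**Corollary C.** Iterate Theorem B for $\Xi=\mathcal F(-D)$, using controlled transforms. The final sheaf is locally generated by an elementary field $\xi$. By (5.1), this field is tangent to the reduced divisor $E_1$ formed by the preimage of $D$ and all the exceptional divisors.

By [Tem18], the preimage of $E_1$ can be made a normal crossings divisor by blow-ups of smooth centers lying over $E_1$, functorially for regular morphisms of excellent schemes. The automorphism $\exp(\zeta\xi)$ of $\hat{\mathcal O}_p[[\zeta]]$ preserves the ideal of $E_1$, so it lifts to these blow-ups. Reducing modulo $\zeta^2$ shows that $\xi$ lifts to a regular field tangent to the final divisor $E$.

Suppose that this lift is not elementary at a point $q$ over $p$. The proof of Lemma 2.2 gives an admissible weighting $G$ at $q$ with positive weights. Then $\xi(\mathcal O_p)\subset\mathfrak m_p$. The coordinate derivations at $p$ are rational vector fields near $q$, so they lower $G$ by a bounded amount. Hence $G$ is bounded on $\mathfrak m_p\setminus\mathfrak m_p^2$.

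Since $G(\xi^lf)\ge l$, we get $\xi^l(\mathfrak m_p)\subset\mathfrak m_p^2$ for large $l$. This contradicts the fact that $\xi$ is elementary at $p$.

So the lift is elementary everywhere. It lies in the invertible sheaf $\mathcal F'\cap T_{X'}(-\log E)$, which therefore also has $w=\infty$. ∎

## References

[ABTW] D. Abramovich, A. Belotto da Silva, M. Temkin, J. Włodarczyk, *Principalization on logarithmically foliated orbifolds*, arXiv:2503.00926.

[ATW] D. Abramovich, M. Temkin, J. Włodarczyk, *Functorial embedded resolution via weighted blowings up*, Algebra Number Theory 18 (2024).

[Bel] A. Bellaïche, *The tangent space in sub-Riemannian geometry*, Progr. Math. 144, Birkhäuser, 1996.

[Ber] V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, Amer. Math. Soc., 1990.

[Cam] F. Campana, *Connexité rationnelle des variétés de Fano*, Ann. Sci. École Norm. Sup. 25 (1992).

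[CRS] F. Cano, C. Roche, M. Spivakovsky, *Reduction of singularities of three-dimensional line foliations*, RACSAM 108 (2014).

[CS] P. Cascini, C. Spicer, *Recent progress on the Minimal Model Program for foliations*, arXiv:2604.09027.

[EKL] L. Ein, O. Küchle, R. Lazarsfeld, *Local positivity of ample line bundles*, J. Differential Geom. 42 (1995).

[KMM] J. Kollár, Y. Miyaoka, S. Mori, *Rational connectedness and boundedness of Fano manifolds*, J. Differential Geom. 36 (1992).

[LM] Y. Loizides, E. Meinrenken, *Singular Lie filtrations and weightings*, arXiv:2201.00442.

[Mac] D. Maclagan, *Antichains of monomial ideals are finite*, Proc. Amer. Math. Soc. 129 (2001).

[McQ] M. McQuillan, *Very functorial, very fast, and very easy resolution of singularities*, Geom. Funct. Anal. 30 (2020).

[MP] M. McQuillan, D. Panazzolo, *Almost étale resolution of foliations*, J. Differential Geom. 95 (2013).

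[Mos] G. D. Mostow, *Fully reducible subgroups of algebraic groups*, Amer. J. Math. 78 (1956).

[Pan] D. Panazzolo, *Resolution of singularities of real-analytic vector fields in dimension three*, Acta Math. 197 (2006).

[Sei] A. Seidenberg, *Reduction of singularities of the differential equation $A\,dy=B\,dx$*, Amer. J. Math. 90 (1968).

[Tem18] M. Temkin, *Functorial desingularization over $\mathbb Q$: boundaries and the embedded case*, Israel J. Math. 224 (2018).

[Tem25] M. Temkin, *Dream resolution and principalization I: enough derivations*, arXiv preprint, March 2025.

[Wł] J. Włodarczyk, *Functorial resolution by torus actions*, arXiv:2203.03090.
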